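\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{Undecidability of discreteness in hyperbolic 4-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The discreteness problem asks for an algorithm which decides whether
finitely many isometries of $\HH^n$, given as matrices with rational
or algebraic entries, generate a discrete group. We show that no such
algorithm exists when $n\geq 4$. This follows from a dichotomy,
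theorem \ref{main}. Let $\Delta$ be any finitely generated group of
isometries of $\HH^n$ containing the lattice $\SO^+(n,1;\ZZ)$. We find
finite sets $X,Y\subset\Delta$ and an element $\tau\in\Delta$ such
that for each $m\geq 0$, the set $X\cup\tau^mY\tau^{-m}$ either
generates all of $\Delta$, or is a free basis of a discrete group with
non-empty domain of discontinuity. No algorithm can tell from $m$
which alternative holds.

In dimension three, finitely generated Kleinian groups are well
understood. Agol \cite{Agol} and Calegari--Gabai \cite{CG} proved that
their quotient manifolds are tame, and they are classified by their
end invariants \cite{BCM}. Tameness and Canary's covering theorem
\cite{Canary} imply that a finitely generated subgroup of a lattice is
geometrically finite or a virtual fiber. This is one of the
ingredients in the solution of the membership problem for 3-manifold
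groups by Friedl and Wilton \cite{FW}. In dimension four, Kapovich and
Potyagailo showed that Ahlfors' finiteness theorem fails \cite{KP}
(see the survey \cite{Ksurvey}), and Sun showed that non-uniform
arithmetic lattices are not LERF \cite{Sun}. Those examples leave room
for an effective theory of higher dimensional Kleinian groups. Our
results rule this out, even for free groups.

There are several earlier results on the discreteness problem. Gilman
and Maskit solved it for 2-generator subgroups of $\PSL_2(\RR)$
\cite{GM}, and Riley gave a procedure which certifies discreteness by
finding a fundamental polyhedron \cite{Riley}. Kapovich proved that
discreteness in $\PSL_2(\CC)$ is undecidable for a Blum--Shub--Smale
machine \cite{Kdiscrete}. His theorem concerns arbitrary complex
input, and does not apply to rational or algebraic matrices. This
problem, and the related ones below, are discussed in \cite{Kalg,KDK}.

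The dichotomy has other consequences (corollaries \ref{problems} and
\ref{membership}). Given finitely many elements of $\SO^+(4,1;\ZZ)$,
one cannot decide whether the group they generate is free, has finite
index, has full limit set, or is geometrically finite. In particular,
freeness is undecidable for groups of $5\times5$ integer matrices. The
analogous statement for semigroups is known \cite{KBS}, but we know of
no earlier proof for groups of integer matrices of any size. Also,
$\SO^+(4,1;\ZZ)$ has a finitely generated free subgroup with
unsolvable membership problem, whose distortion in $\HH^4$ exceeds
every recursive bound. The usual source of such phenomena in linear
groups is Mihailova's construction in $F_2\times F_2$ \cite{Mih}. It
is not available here, since a Kleinian group cannot contain
$F_2\times F_2$.

The method has two further applications. Theorem \ref{psl} gives a
finitely generated non-discrete subgroup of $\PSL_2(\CC)$ with
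unsolvable membership problem. Theorem \ref{hyperbolic} gives a
word-hyperbolic group in which the membership problem for a finitely
generated \emph{free} subgroup is unsolvable. Rips constructed
finitely generated subgroups of hyperbolic groups with unsolvable
membership problem \cite{Rips}, but his subgroups are not finitely
presented. The most distorted free subgroups previously known to us
are the Ackermannian examples of Brady, Dison and Riley \cite{BDR}.

We do not settle the discreteness problem for $\PSL_2(\CC)$ with
algebraic input. Our Kleinian groups contain parabolics, and we do not
treat cocompact lattices. The number of generators is fixed, but we
have not estimated it.

Here is the plan of the proof. Section \ref{programs} constructs a
reversible program, acting on one integer by affine maps, which has an
undecidable orbit. In sections \ref{whitehead} and \ref{gluing} we
glue fibers of different fibrations of a cover of the Whitehead link
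exterior into a surface. The lifts of one fixed closed curve to the
corresponding covering space carry out the program. In section
\ref{realization} this configuration is placed in $\HH^4$, with the
closed curve parabolic. A second parabolic commuting with it is then
transported along the computation. In section \ref{discreteness} we
add generators which play ping-pong with everything else, unless the
computation brings this parabolic to them.

Surfaces built from mismatched fibers were introduced by Rubinstein
and Wang \cite{RW}, and Sun \cite{Sun} used them to find non-separable
subgroups of hyperbolic lattices. His construction is the closest
antecedent of ours. Computing with piecewise affine maps of $\ZZ$ goes
back to Minsky \cite{Minsky} and Conway \cite{Conway}, and reversible
computation to Bennett \cite{Bennett} and Morita \cite{Morita}.
Detecting a coset by adjoining a commuting letter is a classical
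device from work on the word problem, and the final step is in the
spirit of the Adian--Rabin theorem (see \cite{LS}).

\section{Definitions}

We use the hyperboloid model of $\HH^n$, for the form
$$x\cdot y=-x_0y_0+x_1y_1+\dots+x_ny_n .$$
Let $\Lambda_n=\SO^+(n,1;\ZZ)$ be the group of orientation preserving
isometries with integer matrices. It is a non-uniform lattice. A
\emph{Kleinian group} is a discrete group of isometries of $\HH^n$. It
is of the \emph{second kind} if its limit set is not the whole sphere.

Half-spaces are open. A vector $v$ with $v\cdot v=1$ defines the
half-space $U(v)=\{x\in\HH^n: x\cdot v>0\}$. If $v$ is integral, so is
the reflection $x\mapsto x-2(x\cdot v)v$ in its boundary.

An isometry $b$ \emph{pairs} two disjoint half-spaces $B^-,B^+$ if
$b(\HH^n-B^-)\subset B^+$, or equivalently
$b^{-1}(\HH^n-B^+)\subset B^-$. Suppose that each member of a family
of isometries pairs two half-spaces, and that all of these half-spaces
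are disjoint. Then a non-empty reduced word in the family carries the
complement of their union into their union. We refer to this as
\emph{ping-pong}.

The \emph{membership problem} for a subgroup of a finitely generated
group is to decide whether a given word in the generators represents
an element of the subgroup. We let $\NN=\{0,1,2,\dots\}$.

If $P<G$ and $\gen e$ is a cyclic group, then
\begin{equation}\label{semidirect}
G*_P(P\times\gen e)=\Big(\mathop{*}_{gP\in G/P} g\gen e g^{-1}\Big)\rtimes G ,
\end{equation}
where $G$ permutes the free factors. The same holds when several such
extensions are made at once, with one family of free factors for each.

\begin{definition}\label{admissible}
Let $G$ be a group with subgroups $P_1,P_2$ and homomorphisms
$\alpha,\beta:G\to\ZZ$. These data are \emph{admissible} if
$$\alpha(P_1)\neq0,\qquad \beta(P_1)=0,\qquad
\alpha(P_2)=0,\qquad \beta(P_2)\neq0,$$
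and $\ker(x\alpha+y\beta)$ is finitely generated for all positive
integers $x,y$.
\end{definition}

\section{Reversible programs}\label{programs}

\begin{definition}
A \emph{program} is a finite directed graph, whose vertices are called
\emph{states} and whose edges are called \emph{arrows}. Each arrow is
labelled by a bijection between two residue classes,
$$r+qx\longmapsto r'+q'x\qquad(x\in\ZZ),$$
with $q,q'>0$. The arrows leaving a state must have disjoint domains,
and the arrows entering a state must have disjoint ranges.
\end{definition}

If $S$ is the set of states, the arrows define an injective partial
map $T$ of $S\times\ZZ$. The \emph{orbit} of a point consists of all
its images under those positive and negative powers of $T$ which are
defined there, together with the point itself.

\begin{lemma}\label{program}
There is a program with states $s_0,s_1$ such that, if $\mathcal O$ is
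the orbit of $(s_1,1)$, then
\begin{enumerate}
\item $(s_1,1)$ is not in the range of $T$;
\item $Z=\{t:(s_0,t)\in\mathcal O\}$ is a non-recursive set of
positive integers;
\item no point $(s_0,t)$ with $t>0$ is periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
The construction uses the methods of \cite{Bennett,Morita}; we include
the details. An \emph{instruction} multiplies $t$ by a fixed positive
rational, on a finite union of residue classes where the result is an
integer. It can be written as finitely many arrows with disjoint
domains and disjoint ranges. We will use only instructions, so the
sign of $t$ is preserved.

Our programs will have an \emph{entrance}, which no arrow enters, and
an \emph{exit}, which no arrow leaves. A program \emph{takes} $t$ to
$t'$ if an iterate of $T$ carries (entrance, $t$) to (exit, $t'$).
Such programs may be concatenated. They may also be reversed, by
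inverting every arrow.

For a prime $p$ and an integer $u>1$ prime to $p$, let $L(p,u)$ be the
following program, with one state between its entrance and exit. One
enters this state by the identity on $\{u\nmid t\}$, loops at it by
$t\mapsto ut/p$ on $\{p\mid t\}$, and leaves it by the identity on
$\{p\nmid t\}$. Then $L(p,u)$ takes $p^at$ to $u^at$ whenever
$p\nmid t$ and $u\nmid t$.

Let $g$ be a partial recursive function. It is computed by a counter
machine \cite{Minsky}. Store the counters as the exponents of distinct
primes in $t$. Incrementing, decrementing and testing for zero become
instructions. So we get a graph of instructions which takes $2^x$ to
$3^{g(x)}$ whenever $g(x)$ is defined, and which is a program except
that ranges may overlap. After inserting identity instructions, we may
assume that at most two instructions enter each state.

Choose unused primes $p,p',p''$. Wherever two instructions enter a
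state, number them $\epsilon=0,1$. Follow instruction $\epsilon$ by its
own copy of $L(p,p')$, and then by multiplication by $p^\epsilon$ on
$\{p\nmid t\}$. The two branches now have disjoint ranges. Send both
into one copy of $L(p',p^2)$, which exits at the original state. If
$p'\nmid t$, the only effect of this detour is to change the exponent
$h$ of $p$ to $2h+\epsilon$. We obtain a program $\Pi$ taking $2^x$ to
$3^{g(x)}p^h$, for some $h$ depending on $x$. It ignores any factor
which is a power of $p''$.

Now concatenate $\Pi$, $L(3,p'p'')$, $L(p',3)$, the reverse of $\Pi$,
and $L(p'',3)$. The result takes $2^x$ to $2^x3^{g(x)}$. Exchanging
the roles of $2$ and $3$ gives a program taking $3^y$ to
$2^{g(y)}3^y$.

Let $f:\NN\to\NN$ be an injective recursive function with
non-recursive range. Follow the first of these programs for $g=f$ by
the reverse of the second for $g=f^{-1}$. This gives a program
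$\Sigma$ taking $2^x$ to $3^{f(x)}$ for every $x\in\NN$. Call its
entrance $s_1$ and its exit $s_0$. Concatenate $\Sigma$ with a
reversed copy of itself, which ends at a state $s_1'$. Finally add the
arrow $t\mapsto 2t$ from $s_1'$ to $s_1$.

Since $1$ is odd, (1) holds. The orbit $\mathcal O$ runs through
$$(s_1,2^x),\quad (s_0,3^{f(x)}),\quad (s_1',2^x),\quad (s_1,2^{x+1})$$
for $x=0,1,2,\dots$, and visits $s_0$ at no other time. So
$Z=\{3^{f(x)}:x\in\NN\}$, which gives (2). A periodic orbit through
$s_0$ would have to visit $s_1$. But $t$ doubles between consecutive
visits to $s_1$, and (3) follows.
\end{proof}

\section{The Whitehead link}\label{whitehead}

The two components of the Whitehead link have linking number zero, and
its group is a finite index subgroup of $\PSL_2(\ZZ[i])$ \cite{MR}.
Let $\alpha,\beta$ be the homomorphisms from this group to $\ZZ$ given
by linking number with the two components.

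\begin{theorem}[Thurston \cite{Thurston}]\label{fibered}
If $x,y$ are non-zero integers, then $x\alpha+y\beta$ is induced by a
fibration of the exterior of the Whitehead link over the circle.
\end{theorem}

Consider the null vectors $\eta_1=(1,1,0,0)$ and $\eta_2=(1,-1,0,0)$.

\begin{lemma}\label{group}
There is a torsion-free subgroup $G<\Lambda_3$ of finite index,
congruent to the identity mod $2$, with the following properties. The
vectors $\eta_1,\eta_2$ represent different cusps of $\HH^3/G$. If
$P_j$ is the stabilizer of $\eta_j$, there are $\alpha,\beta$ making
$(G,P_1,P_2,\alpha,\beta)$ admissible, and each $x\alpha+y\beta$ with
$x,y>0$ is induced by a fibration.
\end{lemma}

\begin{proof}
Let $\PSL_2(\CC)$ act on the Hermitian matrices
$$\begin{pmatrix}x_0+x_1&x_2+ix_3\\x_2-ix_3&x_0-x_1\end{pmatrix}.$$
This makes $\PSL_2(\ZZ[i])$ commensurable with $\Lambda_3$, and
identifies $\infty,0$ with the lines through $\eta_1,\eta_2$. The
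group $\mathrm{PGL}_2(\QQ(i))$ commensurates $\PSL_2(\ZZ[i])$, and is
2-transitive on its parabolic fixed points. So we may conjugate the
link group, keeping it commensurable with $\Lambda_3$, until $\infty$
and $0$ represent the first and second components of the link. Let $G$
be its intersection with the level $2$ congruence subgroup of
$\Lambda_3$, and restrict $\alpha,\beta$ to $G$. Their values on
$P_1,P_2$ are as required, because the linking number is zero. The
fibrations of theorem \ref{fibered} lift to the finite cover.
\end{proof}

\section{Gluing fibers}\label{gluing}

Let $(G,P_1,P_2,\alpha,\beta)$ be admissible, and define
$$D=(P_1\times\gen{e_1})*_{P_1}G*_{P_2}(P_2\times\gen{e_2}),
\qquad w=e_2e_1 .$$
Here $e_1,e_2$ have infinite order, except in section \ref{hypgroups},
where they have order $3$. The arguments of this section apply to both
cases. Let $\mathcal T$ be the Bass--Serre tree of this splitting
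\cite{Serre}. Its vertices are the cosets of $G$ and of
$P_j\times\gen{e_j}$, and its edges are the cosets of $P_j$.

\begin{theorem}\label{coset}
There are a finitely generated subgroup $H<D$, an element $\tau\in G$,
and a non-recursive set $A\subset\NN$, such that
\begin{enumerate}
\item $H$ contains $K=\ker(\alpha+\beta)$;
\item for $m\in\NN$, we have $\tau^m\in H\gen w$ if and only if
$m\in A$;
\item $H\cap\tau^m\gen w\tau^{-m}=1$ for all $m\in\NN$.
\end{enumerate}
If $G$ is the group of lemma \ref{group}, then $H$ is free. The same
is true if $P_1,P_2$ are cyclic and the kernels in definition
\ref{admissible} are free.
\end{theorem}

\begin{proof}
Take the program of lemma \ref{program}, with set of states $S$ and
set of arrows $\mathcal A$. Let $Q>0$ be a common multiple of all the
moduli $q,q'$ in its labels. To each state $s$, and to each arrow $a$
labelled $r+qx\mapsto r'+q'x$, assign the classes
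$$c_s=Q\alpha+Q\beta,\qquad c_a=\frac Qq\,\alpha+\frac Q{q'}\,\beta .$$
Let $G$ act on $\Xi=(S\sqcup\mathcal A)\times\ZZ$ by
$g(v,t)=(v,t+c_v(g))$. The stabilizers are finitely generated. Each of
$G,P_1,P_2$ has finitely many orbits, since every $c_v$ is non-zero on
$P_1$ and on $P_2$.

If $a$ goes from $s$ to $s'$, with the label above, put
$$e_1(s,r+qx)=(a,x),\qquad e_2(a,x)=(s',r'+q'x).$$
By the definition of a program, $e_1$ and $e_2$ are injective partial
maps of $\Xi$, and $e_2e_1=T$ on $S\times\ZZ$. An element $g\in P_1$
adds $Q\alpha(g)$ to $r+qx$, and adds $(Q/q)\alpha(g)$ to $x$. So the
domain and range of $e_1$ are $P_1$-invariant, and $e_1$ commutes with
$P_1$. Likewise for $e_2$ and $P_2$. We let $e_j^{-1}$ act as the
inverse of $e_j$, and declare any other non-trivial element of
$\gen{e_j}$ to be nowhere defined. The domain and range of $e_j$ are
disjoint, so at each point at most one non-trivial element of
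$\gen{e_j}$ is defined.

\emph{A partial action of $D$.} Consider words
$g_kf_kg_{k-1}\cdots f_1g_0$ with $g_i\in G$ and
$1\neq f_i\in\gen{e_{j_i}}$. Such a word is \emph{reduced} if there is
no $i$ with $j_i=j_{i+1}$ and $g_i\in P_{j_i}$. It \emph{applies} to
$\zeta\in\Xi$ if its letters can be applied in turn, from the right.

Suppose that a word applies to $\zeta$ and fails to be reduced at $i$.
By the last observation, $f_{i+1}=f_i^{-1}$. So we may replace
$f_{i+1}g_if_i$ by $g_i$ without changing the result. By the normal
form theorem, two reduced words for the same element of $D$ differ by
sliding elements of $P_{j_i}$ across the letters $f_i$. This affects
neither whether the word applies nor the result. Thus, if some word
for $d\in D$ applies to $\zeta$, then every reduced word for $d$ does,
with the same result. We then say that $d\zeta$ is defined. Clearly
$d^{-1}(d\zeta)=\zeta$, and $(d'd)\zeta=d'(d\zeta)$ whenever the right
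side is defined. The word $(e_2e_1)^k$ is reduced, so $w^k$ acts on
$S\times\ZZ$ exactly as $T^k$ does, for every $k\in\ZZ$.

\emph{The subgroup $H$.} Write $c_{s_0}(G)=l\ZZ$ with $l>0$. The set
$Z$ of lemma \ref{program} meets some residue class mod $l$ in a
non-recursive set. Let $t_0$ be the least element of that set, choose
$\tau\in G$ with $c_{s_0}(\tau)=-l$, and put
$$\xi=(s_0,t_0),\qquad H=\{d\in D: d\xi=\xi\},\qquad
A=\{m\in\NN:t_0+lm\in Z\}.$$
Then $H$ is a subgroup, $A$ is not recursive, and (1) holds. We have
$\tau^m\in H\gen w$ if and only if $\tau^{-m}\xi=w^k\xi$ for some $k$.
Since $\xi\in\mathcal O$ and $\tau^{-m}\xi=(s_0,t_0+lm)$, this proves
(2). If $\tau^mw^k\tau^{-m}\in H$, then $T^k$ fixes $(s_0,t_0+lm)$. So
$k=0$ by lemma \ref{program}(3), which proves (3).

\emph{The structure of $H$.} Let $\mathcal T_0\subset\mathcal T$
contain the vertices $dG$ for which $d^{-1}\xi$ is defined. Whenever
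$d^{-1}\xi$ lies in the domain of $e_j$, include also the path of
length two from $dG$ to $de_j^{-1}G$. The midpoint of such a path has
valence two in $\mathcal T_0$, so we regard the path as one edge.
Following a word letter by letter shows that $\mathcal T_0$ is
connected, and it is $H$-invariant.

Let $\Xi_0$ be the set of points $d^{-1}\xi$. If
$d^{-1}\xi=d'^{-1}\xi$, then $d'd^{-1}\in H$. Hence the vertices of
$H\backslash\mathcal T_0$ correspond to the $G$-orbits in $\Xi_0$, and
the edges to the $P_j$-orbits in $\Xi_0$ on which $e_j$ is defined.
The vertex and edge groups are the stabilizers of points of these
orbits in $G$ and $P_j$ respectively. So $H$ is the fundamental group
of a finite graph of groups with vertex groups $\ker c_v$, and is
finitely generated. If $P_1,P_2$ are cyclic, the edge groups are
trivial, and $H$ is free when the vertex groups are.

Now let $G$ be the group of lemma \ref{group}. A $G$-orbit in
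$\{v\}\times\ZZ$ describes an infinite cyclic cover $F\times\RR$ of
the compact 3-manifold, where $F$ is a connected fiber for $c_v$. The
$P_j$-orbits in it correspond to the boundary circles of $F$ on the
torus of $P_j$, and their stabilizers are the groups of these circles.
The two tori are distinct, and each $P_j$-orbit is matched by $e_j$ or
$e_j^{-1}$ with at most one other. So $H$ is the fundamental group of
a compact connected surface, obtained by gluing finitely many fibers
along pairs of boundary circles. The point $(s_1,1)$ lies in $\Xi_0$,
and is in neither the domain nor the range of $e_2$. The corresponding
circle is not glued, so the surface has boundary and $H$ is free.
\end{proof}

\section{A Kleinian realization}\label{realization}

Fix $n\geq4$. Let $G$ be the group of lemma \ref{group}, acting on the
coordinates $x_0,\dots,x_3$ and fixing the others. Let $v_0$ be the
unit vector in the $x_4$ direction, and put
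$$v_1=\eta_1-v_0,\qquad v_2=\eta_2-v_0,\qquad \omega=\tfrac12(v_1+v_2).$$
The $v_j$ are integral unit vectors with $v_i\cdot v_j=-1$ for
$i\neq j$. The vector $\omega$ is integral and null, and is orthogonal
to $v_1$ and $v_2$. Let $\rho_j$ be the reflection in $v_j$. Then
$\rho_0$ commutes with $G$, and $\rho_j$ commutes with $P_j$ for
$j=1,2$.

\begin{lemma}\label{disjoint}
The half-spaces $U(v_0)$ and $U(gv_j)$, for $j=1,2$ and
$gP_j\in G/P_j$, are pairwise disjoint.
\end{lemma}

\begin{proof}
If $v+v'$ is non-zero, null or timelike, and future pointing, then
$x\cdot(v+v')<0$ on $\HH^n$, so $U(v)\cap U(v')=\emptyset$. This
applies to $v_0+gv_j=g\eta_j$. For two of the other half-spaces,
translate so that they are $U(gv_i)$ and $U(v_j)$, with
$g\eta_i\neq\eta_j$. These are distinct primitive null vectors, so
$g\eta_i\cdot\eta_j<0$. This integer is even, since $g\equiv1$ mod $2$
and $\eta_i\cdot\eta_j\in\{0,-2\}$. So
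$gv_i+v_j=g\eta_i+\eta_j-2v_0$ is future pointing, with square
$2\,g\eta_i\cdot\eta_j+4\leq0$.
\end{proof}

Let $\mathcal W$ be the group generated by the reflections in the
boundaries of these half-spaces. It is the free product of the
corresponding groups of order two, and the complement $C$ of the
half-spaces is a fundamental domain for it. The group $G$ preserves
$C$ and permutes the reflections, so
$\gen{\mathcal W,G}=\mathcal W\rtimes G$. Set
$$e_1=\rho_0\rho_1,\qquad e_2=\rho_2\rho_0,\qquad\text{so that}\qquad
w=\rho_2\rho_1 .$$
The conjugates $ge_jg^{-1}$, for $gP_j\in G/P_j$, form a free basis of
the orientation preserving subgroup of $\mathcal W$. By
\eqref{semidirect}, this embeds the group $D$ of section \ref{gluing}
in $\Lambda_n$.

\begin{lemma}\label{marker}
There is an element $z\in\Lambda_n$ which commutes with $w$ and pairs
two $w$-invariant half-spaces $V^-,V^+$, such that the half-spaces
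$dV^\pm$, for $d\gen w\in D/\gen w$, are pairwise disjoint. The
closure of $V^-$ misses the limit set of $G$.
\end{lemma}

\begin{proof}
Pass to the upper half-space model, with $\omega$ at infinity and
coordinates $y=(y_1,\dots,y_n)$, $y_n>0$. The three half-spaces
$U(v_j)$ are mutually tangent, so we may normalize them to be
$$U(v_0)=\{|y|<1\},\qquad U(v_1)=\{y_1>1\},\qquad U(v_2)=\{y_1<-1\}.$$
Every other $U(gv_j)$ is a half-ball in the slab $\{|y_1|<1\}$, and is
tangent to $U(v_0)$. So it lies in $\{|y|\leq3\}$.

The limit set of $G$ lies in the unit sphere. Hence $G$ acts properly
discontinuously near $\omega$, and freely since it is torsion-free.
Choose $R>3$ so that $\{|y|>R\}$ is disjoint from its non-trivial
$G$-translates. The open set
$$N=\{|y|>R,\ |y_1|<1\}$$
lies in $C$. So its translates under $\mathcal W\rtimes G$ are
pairwise disjoint.

Let $u$ be the unit vector in the $x_2$ direction. The map
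$$x\longmapsto x+2(x\cdot\omega)u-2(x\cdot u)\omega-2(x\cdot\omega)\omega$$
is a non-trivial unipotent element of $\Lambda_n$ which fixes
$\omega,v_1,v_2$. It is therefore a Euclidean translation
perpendicular to the $y_1$ axis, say in the positive $y_2$ direction,
and it commutes with $\rho_1,\rho_2$. Let $z$ be a positive power of
it which translates by more than $2R$. Then $z$ pairs
$V^-=\{y_2<-R\}$ and $V^+=\{y_2>R\}$.

The dihedral group $W=\gen{\rho_1,\rho_2}$ preserves $V^+$ and $V^-$,
and the $W$-translates of $N$ cover a dense open subset of each.
Suppose that $d\in D$ and that $d(V^+\cup V^-)$ meets $V^+\cup V^-$.
Then $d\gamma N$ meets $\gamma'N$ for some $\gamma,\gamma'\in W$, so
$d\in W$. Since $d$ preserves orientation, $d\in\gen w$.
\end{proof}

\section{Discreteness and freeness}\label{discreteness}

\begin{theorem}\label{main}
Let $n\geq4$, and let $\Delta$ be a finitely generated group of
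isometries of $\HH^n$ which contains $\Lambda_n$. There are finite
sets $X\subset\Lambda_n$ and $Y\subset\Delta$, an element
$\tau\in\Lambda_n$, and a non-recursive set $A\subset\NN$, such that
the groups
$$\Gamma_m=\gen{X\cup\tau^mY\tau^{-m}},\qquad m\in\NN,$$
have the following properties.
\begin{enumerate}
\item If $m\in A$, then $\Gamma_m=\Delta$.
\item If $m\notin A$, then $\Gamma_m$ is a Kleinian group of the
second kind, freely generated by the given elements.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $H,K,\tau,A$ from theorem \ref{coset}, for the group
$D<\Lambda_n$ of section \ref{realization}. Take $z,V^\pm$ from lemma
\ref{marker}. Let $X$ consist of $z$ and a free basis of $H$.

Let $g_1,\dots,g_k$ generate $\Delta$. The group $K$ is a non-trivial
normal subgroup of $G$, so it is non-elementary and has the same limit
set. Choose loxodromic elements $p_i,q_i\in K$ so that the attracting
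points $p_i^+$ and repelling points $q_i^-$ are $2k$ distinct points,
and $g_i(q_i^+)\neq p_i^-$. Choose small half-spaces $B_i^+,B_i^-$
about $p_i^+,q_i^-$, disjoint from each other and from $V^-$. For
large $l$, the element
$$a_i=p_i^l\,g_i\,q_i^l$$
pairs $B_i^-$ and $B_i^+$. So $b_i=za_iz^{-1}$ pairs the half-spaces
$zB_i^\pm$, which lie in $V^+$. Let $Y=\{b_1,\dots,b_k\}$.

Suppose that $m\in A$. Then $\tau^m=hw^j$ for some $h\in H$ and
$j\in\ZZ$. Since $z$ commutes with $w$,
\begin{equation}\label{transport}
\tau^mz\tau^{-m}=hzh^{-1}\in\gen X .
\end{equation}
It follows that $\Gamma_m$ contains each $\tau^ma_i\tau^{-m}$. It also
contains $K=\tau^mK\tau^{-m}$, and therefore each
$\tau^mg_i\tau^{-m}$. These generate $\tau^m\Delta\tau^{-m}=\Delta$,
which proves (1).

Suppose that $m\notin A$. By theorem \ref{coset}, the cosets $\gen w$
and $\tau^m\gen w$ lie in different $H$-orbits of $D/\gen w$, and $H$
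acts freely on both orbits. By lemma \ref{marker}, the half-spaces
$$hV^+,\quad hV^-,\quad h\tau^mV^+,\quad h\tau^mV^-\qquad(h\in H)$$
are pairwise disjoint. Let $F$ be the abstract free group on $z$ and
the $\tau^mb_i\tau^{-m}$. Every element of $F*H$ has the form $\nu h$,
where $h\in H$ and $\nu$ is a reduced word in the $H$-conjugates of
the generators of $F$. These conjugates pair the half-spaces
$$h'V^\pm\qquad\text{and}\qquad h'\tau^mzB_i^\pm\subset h'\tau^mV^+
\qquad(h'\in H).$$
All of them are disjoint from one another, and from every
$H$-translate of $O=\tau^mV^-$.

If $\nu$ is non-empty, then ping-pong puts $\nu hO$ in the union of
these half-spaces, so it misses $O$. If $\nu$ is empty and $h\neq1$,
then again $hO$ misses $O$. Thus every non-trivial element of $F*H$
moves the half-space $O$ off itself. So $F*H\to\Gamma_m$ is an
isomorphism, $\Gamma_m$ is discrete, and its limit set misses the open
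disk at infinity of $O$. This proves (2).
\end{proof}

\begin{corollary}\label{problems}
Let $n\geq4$. For some fixed $k$, no algorithm decides whether $k$
given elements of $\SO^+(n,1;\QQ)$ generate a discrete group. For some
fixed $k$, and for each of the following properties, no algorithm
decides whether the group generated by $k$ given elements of
$\Lambda_n$
\begin{enumerate}
\item is free, or is freely generated by them;
\item is equal to $\Lambda_n$, has finite index in it, or is
isomorphic to it;
\item has the whole sphere as its limit set;
\item is geometrically finite.
\end{enumerate}
\end{corollary}

\begin{proof}
The generators of $\Gamma_m$ are computable from $m$, so it suffices
to see that each property separates the two cases of theorem
\ref{main}. For discreteness, let $\Delta$ be generated by $\Lambda_n$
and a rational rotation of infinite order, such as the one with cosine
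$3/5$ and sine $4/5$. For the rest, let $\Delta=\Lambda_n$. This
lattice contains $\ZZ^2$, so it is not free, and (1)--(3) follow.

For (4), the lattice is geometrically finite. Suppose that $\Gamma_m$
is geometrically finite and $m\notin A$. The intersection of two
geometrically finite subgroups of a discrete group is geometrically
finite \cite{SS}, so $\Gamma_m\cap G$ is geometrically finite. It
contains $K$, so its limit set is $\partial\HH^3$, and it has finite
index in $G$. Then the free group $\Gamma_m$ contains $\ZZ^2$, a
contradiction.
\end{proof}

\begin{corollary}\label{membership}
For $n\geq4$, every lattice commensurable with $\Lambda_n$ has a
finitely generated free subgroup with unsolvable membership problem.
For $o\in\HH^n$, the word length of an element $\gamma$ of this
subgroup is not bounded by any recursive function of
$\lceil d(o,\gamma o)\rceil$.
\end{corollary}

\begin{proof}
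Let $\Delta=\Lambda_n$ and $\Gamma=\gen X$, a free group by theorem
\ref{main}(2). If $m\in A$, then $\tau^mz\tau^{-m}\in\Gamma$ by
\eqref{transport}. Conversely, this inclusion was all that we used to
deduce $\Gamma_m=\Delta$, so it implies $m\in A$. Hence membership in
$\Gamma$ is undecidable.

If $\Lambda'$ is commensurable with $\Lambda_n$, then $\Gamma$ is a
finite union of cosets of $\Gamma\cap\Lambda'$, and membership in the
finite index subgroup $\Lambda_n\cap\Lambda'$ of $\Lambda_n$ is
decidable. So an algorithm for $\Gamma\cap\Lambda'$ in $\Lambda'$ would
give one for $\Gamma$. Finally, a recursive bound on word length would
let us decide membership, by comparing a given matrix with finitely
many others.
\end{proof}

\section{Non-discrete subgroups of $\PSL_2(\CC)$}

The remaining applications use the element $z$ abstractly. For $D$ as
in section \ref{gluing}, and a non-trivial cyclic group $\gen z$, let
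$$E=D*_{\gen w}(\gen w\times\gen z).$$

\begin{lemma}\label{abstract}
The subgroup $\gen{H,z}<E$ is isomorphic to $H*\gen z$, and has
unsolvable membership problem.
\end{lemma}

\begin{proof}
In the decomposition \eqref{semidirect} of $E$, this subgroup is the
semidirect product of $H$ with the free product of the factors indexed
by the $H$-orbit of the coset $\gen w$. By theorem \ref{coset}, $H$
acts freely on this orbit, and the orbit contains $\tau^m\gen w$ if
and only if $m\in A$. So the subgroup is $H*\gen z$, and it contains
$\tau^mz\tau^{-m}$ if and only if $m\in A$.
\end{proof}

\begin{lemma}\label{axis}
Suppose that $P_1\cap P_2=1$ and $d\in D-\gen w$. Then suitable powers
of $w$ and $dwd^{-1}$ generate a free group of rank two. In
particular, $\gen w$ is malnormal in $D$.
\end{lemma}

\begin{proof}
The element $w$ translates a line $\ell\subset\mathcal T$ by four
edges. The types of the vertices along $\ell$ repeat in the order
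$G$, $P_2\times\gen{e_2}$, $G$, $P_1\times\gen{e_1}$. At a vertex of
type $G$, the stabilizers of the two edges of $\ell$ intersect in a
conjugate of $P_1\cap P_2$. So only the identity fixes a ray of
$\ell$.

If $\ell\cap d\ell$ is bounded, the lemma follows from ping-pong on
$\mathcal T$. Otherwise the lines share a ray. Then $dwd^{-1}$ agrees
with $w^{\pm1}$ on a subray, so $dwd^{-1}=w^{\pm1}$ and $d\ell=\ell$.
If $d$ reversed $\ell$, it would exchange two edges at a vertex. At a
vertex of type $G$ these edges have different types. At the other
vertices, the stabilizer permutes the edges as $\gen{e_j}$ acts on
itself, and $\gen{e_j}$ has no element of order two. So $d$ translates
$\ell$, by a multiple of four. Then $d\in\gen w$, a contradiction.
\end{proof}

\begin{theorem}\label{psl}
There is a finitely generated subgroup of $\PSL_2(\CC)$ which contains
a finitely generated free subgroup with unsolvable membership problem.
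\end{theorem}

\begin{proof}
Let $G$ be the group of lemma \ref{group}, viewed in
$\PSL_2(\overline{\QQ})$ with $P_1,P_2$ fixing $\infty,0$. Let
$e_1,e_2,z$ have infinite order. By lemma \ref{abstract}, it suffices
to embed $E$ in $\PSL_2(\CC)$. We use the standard argument with
leading coefficients. Choose algebraically independent $x,y\in\CC$,
and set
$$e_1=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
e_2=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$
Then $e_j$ commutes with $P_j$. A conjugate $ge_j^kg^{-1}$ has the
form $1+kxM$, where $M$ is nilpotent, and its kernel and image are the
line representing the fixed point of $gP_jg^{-1}$. Different free
factors in \eqref{semidirect} give different lines. So a non-empty
reduced product of such conjugates is a polynomial in $x$ of positive
degree, and does not lie in $G$. Thus $D$ embeds.

The trace of $w$ is $2+x^2$, so $w$ is diagonalizable. Let $\pi_\pm$
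be the projections onto its eigenspaces, and set
$z=y\pi_++y^{-1}\pi_-$, which commutes with $w$. For $k\neq0$, the
highest power of $y$ in $dz^kd^{-1}$ is $y^{|k|}$, with coefficient
$d\pi_\pm d^{-1}$. Its kernel and image are the fixed points of
$dwd^{-1}$. By lemma \ref{axis}, conjugates of $w$ belonging to
different cosets of $\gen w$ do not generate a solvable group, so they
have no common fixed point. Hence a non-empty reduced product of
conjugates $dz^kd^{-1}$ has positive degree in $y$, and does not lie
in $D$. By \eqref{semidirect}, $E$ embeds.
\end{proof}

\section{Hyperbolic groups}\label{hypgroups}

We use two known results.

\begin{theorem}[Dowdall--Kapovich--Leininger \cite{DKL}]\label{fbc}
There is a word-hyperbolic free-by-cyclic group $G$ with $b_1(G)=2$,
and a non-empty open convex cone in $H^1(G;\RR)$ in which every
integral class has finitely generated free kernel.
\end{theorem}

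\begin{theorem}[Bestvina--Feighn \cite{BF}, Kharlampovich--Myasnikov
\cite{KM}]\label{combination}
An amalgam of two word-hyperbolic groups along an infinite cyclic
subgroup which is malnormal in one of them is word-hyperbolic.
\end{theorem}

\begin{theorem}\label{hyperbolic}
There is a word-hyperbolic group which contains a finitely generated
free subgroup with unsolvable membership problem.
\end{theorem}

\begin{proof}
Take $G$ as in theorem \ref{fbc}, and linearly independent integral
classes $\alpha,\beta$ in the cone. Choose an element on which $\beta$
vanishes and $\alpha$ does not, and let $P_1$ be the maximal cyclic
subgroup containing it. Choose $P_2$ in the same way, with $\alpha$
and $\beta$ exchanged. These data are admissible, and the group $H$ of
theorem \ref{coset} is free. Let $e_1,e_2,z$ have order $3$.

Since $G$ is torsion-free and hyperbolic, $P_1$ and $P_2$ are
malnormal in it. So $D_1=G*_{P_1}(P_1\times\gen{e_1})$ is hyperbolic
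by theorem \ref{combination}. The values of $\beta$ show that no
non-trivial element of $P_2$ is conjugate in $G$ into $P_1$. Such an
element therefore fixes only one vertex of the tree of $D_1$, and it
follows that $P_2$ is malnormal in $D_1$. So $D$ is hyperbolic. By
lemma \ref{axis} and theorem \ref{combination}, so is $E$.

By lemma \ref{abstract}, the subgroup $H*\gen z$ of $E$ has unsolvable
membership problem. It is a finite union of cosets of a finitely
generated free subgroup, whose membership problem is therefore
unsolvable as well.
\end{proof}

\end{document}
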